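\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newcommand{\R}{\mathbb R}
\newcommand{\vT}{\mathcal T}
\newcommand{\vL}{\mathcal L}
\newcommand{\vM}{\mathcal M}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\one}{\mathbf 1}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{rmk}[thm]{Remark}

\title{\sc Sharp Mass Concentration for $L^2$ Solutions\\ of the Critical Nonlinear Schr\"odinger Equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that every $L^2$ solution of $iu_t+\Delta u+|u|^{4/N}u=0$ that blows up at a finite time $T$ concentrates the mass of the ground state, up to any $\eps>0$, in balls of radius $C\sqrt{(T-t)/\log|\log(T-t)|}$ along a sequence of times. There is no assumption on the dimension, or on the size, symmetry or regularity of the data. This is the sharp form of the theorem of Bourgain and of B\'egout and Vargas. Kwak and Kwon had obtained this radius for radial solutions with $N\ge2$. For $N\ge4$ we prove more. The ground state mass is concentrated at the parabolic scale at \emph{every} time near $T$, which removes the mass restriction from a theorem of Keraani, and concentration at each smaller scale recurs after an explicit waiting time.
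\end{abstract}

\tableofcontents

\section{Introduction and main results}

Let $N\ge1$, $q=\frac{2(N+2)}N$ and $F(u)=|u|^{4/N}u$. Each $u_0\in L^2(\R^N)$ generates a unique maximal solution $u\in C([0,T);L^2)\cap L^q_{\rm loc}([0,T);L^q)$ of
\begin{equation}\label{nls}
iu_t+\Delta u+F(u)=0,\qquad u(0)=u_0 .
\end{equation}
The mass $\|u(t)\|_{L^2}^2$ is conserved, and $u\notin L^q([0,T)\times\R^N)$ if $T<\infty$ (see \cite{C}). Let $Q$ be the positive radial solution of $-\Delta Q+Q=F(Q)$ in $H^1$, and let $M_Q=\|Q\|_{L^2}^2$. Dodson \cite{D} proved that solutions of mass less than $M_Q$ are global and scatter. The defocusing equation has no blow-up \cite{D2}, and a positive coupling constant can be scaled out, so \eqref{nls} is the only case to consider. We measure concentration by
$$
\vM(f,r)=\sup_{c\in\R^N}\int_{|x-c|<r}|f(x)|^2dx .
$$

For $H^1$ data, concentration of the mass $M_Q$ goes back to Merle and Tsutsumi \cite{MT} and Nawa \cite{Na}, and Zhang \cite{Z} has recently described the limit of $|u(t)|^2dx$. These arguments use the energy. For $L^2$ data with $T<\infty$, Bourgain \cite{B} ($N=2$) and B\'egout and Vargas \cite[Theorem 1.1]{BV} (all $N$) proved that
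\begin{equation}\label{bv}
\limsup_{t\nearrow T}\vM\big(u(t),\sqrt{T-t}\big)\ge c(N,\|u_0\|_{L^2})>0 .
\end{equation}
In slightly larger balls the constant can be taken to be $M_Q$, by \cite{D} and an argument from \cite{KTV}. Keraani's theorem \cite{K}, extended to all dimensions in \cite{BV} and combined with \cite{D}, gives a bound at all times under a restriction on the mass:
\begin{equation}\label{ker}
\liminf_{t\nearrow T}\vM\big(u(t),A(t)\sqrt{T-t}\big)\ge M_Q\quad\text{if }A(t)\to\infty\text{ and }\|u_0\|_{L^2}^2<2M_Q .
\end{equation}

The closest earlier work is that of Kwak and Kwon \cite{KK}. For every $L^2$ solution with $T<\infty$ they prove
\begin{equation}\label{kk}
\limsup_{t\nearrow T}\vM\big(u(t),r\sqrt{T-t}\big)\ge M_Q\quad\text{for all }r>0 .
\end{equation}
The proof is by compactness and gives no rate. For \emph{radial} solutions with $N\ge2$ they obtain much finer information, including concentration at the scale $\sqrt{(T-t)/\log|\log(T-t)|}$ of the solutions of Perelman \cite{P} and Merle and Rapha\"el \cite{MR}.

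We reach this scale without symmetry. As in \cite{KK}, the double logarithm comes from comparing a lower bound on the radiation with the finiteness of the mass. The combination of a pseudo-conformal transformation with the linear Carleman weights of \cite{KPV,IK} also appears in their proof of \eqref{kk}. Using Duhamel's formula in both time directions to gain decay and regularity is an idea from \cite{KTV,T2}, and Section~\ref{further} uses the integrable dispersive decay of high dimensions as in \cite{T2}. Two further difficulties arise for general $L^2$ data. First, there may be several concentrating pieces, with unknown positions and velocities. We isolate one of them by means of Tao's bilinear estimate \cite{T1}. Second, $|u|^{4/N}$ need not be small at the scale of the Carleman weight. We overcome this with a Green operator that is localized in time, together with conservation of momentum.

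Section~\ref{prelim} collects preliminary results. Section~\ref{uc} contains the unique continuation argument. Theorem~\ref{main} is proved in Section~\ref{mass} and Theorem~\ref{high} in Section~\ref{further}.

\medskip
We write $\vT(t)=e^{it\Delta}$, $\vL=i\partial_t+\Delta$, and $p=-i\partial_{x_1}$, which has symbol $\xi_1$. For $\Omega\subset\R^{1+N}$ we put $\|u\|_\Omega=\|u\|_{L^q(\Omega)}$. A set of times $I$ is identified with $I\times\R^N$. A \emph{symmetry} is a map
$$
(gW)(t,x)=\lambda^{-\frac N2}e^{i(x-x_0)\cdot\xi_0-i(t-t_0)|\xi_0|^2}W(s,y),\qquad
s=\frac{t-t_0}{\lambda^2},\quad y=\frac{x-x_0-2(t-t_0)\xi_0}\lambda ,
$$
and its \emph{tube} is the set of $(t,x)$ for which $(s,y)\in[-1,1]^{1+N}$. We use Strichartz's estimates freely. Our results are the following.

\begin{thm}\label{main}
Let $N\ge1$ and $M,\eps>0$. There is $C=C(N,M,\eps)$ such that every solution of \eqref{nls} with mass at most $M$ and $T<\infty$ satisfies
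$$
\limsup_{t\nearrow T}\vM\left(u(t),\,C\sqrt{\frac{T-t}{\log|\log(T-t)|}}\right)\ge M_Q-\eps .
$$
More precisely, if $0\le t_1<T$, then for every $t$ close enough to $T$ there is $s\in[t_1,t]$ with
\begin{equation}\label{precise}
\vM\left(u(s),\,C\sqrt{\frac{T-s}{\log|\log(T-t)|}}\right)\ge M_Q-\eps .
\end{equation}
\end{thm}

\begin{thm}\label{high}
Let $N\ge4$ and $M,\eps>0$. There is $C=C(N,M,\eps)$ with the following property. For every solution of \eqref{nls} with mass at most $M$ and $T<\infty$, there is $t_*<T$ such that for all $t\in(t_*,T)$:
\begin{enumerate}
\item $\vM\big(u(t),C\sqrt{T-t}\big)\ge M_Q-\eps$;
\item for every $r\in(0,1]$ there is $s\in[t,T)$ with
$$
\log\frac{T-t}{T-s}\le e^{C/r^2}\qquad\text{and}\qquad\vM\big(u(s),r\sqrt{T-s}\big)\ge M_Q-\eps .
$$
\end{enumerate}
\end{thm}

\begin{rmk}
The mass $M_Q$ is optimal, since the pseudo-conformal transform of $e^{it}Q$ blows up with total mass $M_Q$. The radius in Theorem~\ref{main} is optimal up to the constant in every dimension in which log--log solutions exist. They are constructed in \cite{P,MR}; the spectral property used in \cite{MR} is proved for $N=1$ and verified numerically in low dimensions \cite{FMR}. These solutions satisfy $\|\nabla u(t)\|_{L^2}^2\lesssim\log|\log(T-t)|/(T-t)$. By the Gagliardo--Nirenberg inequality, balls of asymptotically smaller radius then carry mass $o(1)$.
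\end{rmk}

\begin{rmk}
For $N\ge4$, part 1 of Theorem~\ref{high} gives \eqref{ker} for all masses. By a covering argument it also gives \eqref{bv} with $\liminf$ in place of $\limsup$. Part 2, with $r^2=C/(\kappa\log|\log(T-t)|)$ and any fixed $\kappa\in(0,1)$, shows that log--log concentration recurs after a logarithmic time at most $|\log(T-t)|^\kappa$. We do not prove part 1 for $N\le3$, and we do not know whether \eqref{kk} holds with $\liminf$ for general $L^2$ data.
\end{rmk}

\section{Preliminary results}\label{prelim}

For $k\in\mathbb Z$ let $I_k=[-2^{-k},-2^{-k-1}]$, and let $J_k\subset(0,1)$ be its image under $t\mapsto1/(1-t)$. Both $|J_k|$ and ${\rm dist}(J_k,\{0,1\})$ are comparable to $2^{-|k|}$. For a function $m$ on $\R$, $\|m\|_{BV}$ is the sum of its supremum norm and its total variation.

\begin{lem}\label{mult}
If $\|m_{t,s}\|_{BV}\le1$, then $\|m_{t,s}(p)\vT(t-s)\|_{L^{q'}\to L^q}\lesssim|t-s|^{-2/q}$, and
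$$
f\longmapsto\int m_{t,s}(p)\vT(t-s)f(s)\,ds
$$
is bounded from $L^{q'}_{t,x}$ to $L^q_{t,x}\cap L^\infty_tL^2_x$. Its norm from $L^{q'}(I_{k'})$ to $L^q(I_k)$, or from $L^{q'}(J_{k'})$ to $L^q(J_k)$, is $O(2^{-|k-k'|/q})$.
\end{lem}

\begin{proof}
A multiplier of bounded variation is an average of projections on half-lines, so it is bounded on $L^q$ by M.~Riesz's theorem. The dispersive estimate gives the first claim. The Hardy--Littlewood--Sobolev inequality then gives the $L^q$ bound, and also the $L^2$ bound after expanding the square. For $|k-k'|\ge2$ the last claim is H\"older's inequality in time.
\end{proof}

Let $v\in C(I;L^2)$ with $\vL v\in L^{q'}(I)$. Divide $I$ into $j$ intervals on which $\vL v$ has equal norms, and on each replace $v$ by the free evolution of one of its values. The resulting function $\tilde v$ satisfies
\begin{equation}\label{piece}
\|v-\tilde v\|_I\lesssim j^{\frac1q-\frac1{q'}}\|\vL v\|_{L^{q'}(I)} .
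\end{equation}
We call a sequence $(v_n)$, defined on time intervals, \emph{bounded} if $\|v_n\|_{L^\infty L^2}+\|\vL v_n\|_{L^{q'}}\lesssim1$.

\begin{lem}\label{tube}
Let $(v_n)$ be bounded.
\begin{enumerate}
\item On a fixed time interval, $(v_n)$ is precompact in $L^2_{\rm loc}$.
\item If $\|v_n\|_{\Omega_n}\gtrsim1$, there are symmetries $g_n$, with scales $\lambda_n$ and tubes $P_n$, such that $\int_{\Omega_n\cap P_n}|v_n|^2\gtrsim\lambda_n^2$. In particular $|\Omega_n\cap P_n|\gtrsim|P_n|$ and $\|v_n\|_{\Omega_n\cap P_n}\gtrsim1$. Along a subsequence, $g_n^{-1}v_n$ has a nonzero limit in $L^2_{\rm loc}$ on the interior of the limit of its time intervals.
\end{enumerate}
\end{lem}

\begin{proof}
For free solutions, part 1 follows from local smoothing \cite{CS} and the Aubin--Lions lemma. The general case follows from \eqref{piece}.

By \cite[Lemmas 3.1 and 3.3]{BV}, a free solution of bounded mass is dominated, up to an error $\eps$ in $L^q$, by $C_\eps\sum_{i\le C_\eps}\lambda_i^{-N/2}\one_{P_i}$, where $P_i$ is a tube of scale $\lambda_i$. With \eqref{piece} this gives
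$$
|v_n|\le r_n+\sum_{i\le C_\eps}\min\big(|v_n|,C_\eps\lambda_i^{-N/2}\big)\one_{P_i},\qquad\|r_n\|_{L^q}\le\eps .
$$
For small $\eps$, one term of the sum has norm $\gtrsim1$ on $\Omega_n$. Its $q$-th power is $O(\lambda_i^{-2}|v_n|^2\one_{P_i})$, which proves the first claim of part 2. The others follow from H\"older's inequality and part 1.
\end{proof}

We next recall the nonlinear profile decomposition \cite{MV,K,BV}; see \cite[Proposition 2.11]{Fan} and \cite[Proposition 3.3]{KK} for this form. Let $u_n$ be solutions of mass at most $M$. Along a subsequence there are symmetries $g_n^j$, functions $\phi^j$ with $\sum_j\|\phi^j\|_{L^2}^2\le M$, and maximal solutions $W^j$ with the following properties.
\begin{itemize}
\item $(g_n^j)^{-1}[\vT(\cdot)u_n(0)]\rightharpoonup\vT(\cdot)\phi^j$. The times $s_n^j=-t_n^j/(\lambda_n^j)^2$ vanish or tend to $\pm\infty$, and $W^j(s_n^j)-\vT(s_n^j)\phi^j\to0$ in $L^2$.
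\item Let $\sigma_n\ge0$. Suppose that $\limsup_n(\sigma_n-t_n^j)/(\lambda_n^j)^2$ is less than the final time of $W^j$ whenever $W^j$ does not scatter forward. Then $\|u_n\|_{[0,\sigma_n]}$ is bounded for large $n$, and $(g_n^j)^{-1}u_n\rightharpoonup W^j$ on every compact interval whose images lie in $[0,\sigma_n]$.
\end{itemize}
The next lemma is a variant of the concentration arguments in \cite{K,KTV,KK}.

\begin{lem}\label{prof}
Let $u_n$ be solutions on $[0,1)$ of bounded mass, with $\|u_n\|_{[0,1)}\to\infty$ (the value $\infty$ is allowed). Along a subsequence there are symmetries $g_n$, a solution $W$ of mass at least $M_Q$, and a compact interval $\Theta$ of positive length, such that $t_n+\lambda_n^2\Theta\subset[0,1)$ and $g_n^{-1}u_n\rightharpoonup W$ on $\Theta\times\R^N$. In particular $\lambda_n\lesssim1$. Moreover, one of the following holds:
\begin{enumerate}
\item $t_n=0$ and $(g_n^{-1}u_n)(0)\rightharpoonup W(0)$;
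\item $t_n/\lambda_n^2\to+\infty$ and $g_n^{-1}[\vT(\cdot)u_n(0)]$ tends weakly to a nonzero free solution.
\end{enumerate}
\end{lem}

\begin{proof}
Some $W^j$ does not scatter forward, since otherwise we could take $\sigma_n=1$. By \cite{D} such profiles have mass at least $M_Q$, so there are finitely many. For each of them $s_n^j=0$ or $s_n^j\to-\infty$. Choose an interval $[\theta_-^j,\theta_+^j]$ of positive length in its lifespan, with $\theta_-^j=0$ if $s_n^j=0$. Put $\sigma_n=\min_j(t_n^j+(\lambda_n^j)^2\theta_+^j)$. Then $\|u_n\|_{[0,\sigma_n]}$ is bounded, so $\sigma_n<1$. Along a subsequence the minimum is attained at a fixed $j$, and that profile has the stated properties.
\end{proof}

\begin{cor}\label{stri}
Given $M,\eps>0$, there is $B=B(N,M,\eps)$ such that the following holds. If a solution of mass at most $M$ satisfies $\vM(u(t),B|I|^{1/2})\le M_Q-\eps$ for all $t$ in a compact interval $I$, then $\|u\|_I\le B$.
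\end{cor}

\begin{proof}
Otherwise take counterexamples with $B=n$, rescale them to $I=[0,1]$, and apply Lemma~\ref{prof}. Weak lower semicontinuity gives $\int_\Theta\int_{|y|<r}|W|^2\le|\Theta|(M_Q-\eps)$ for every $r$, which is false.
\end{proof}

A solution $W$ with $\|W\|_\R<\infty$ has scattering states $W_\pm=\lim_{t\to\pm\infty}\vT(-t)W(t)$. The last lemma says that such a solution cannot reverse its own direction of motion.

\begin{lem}\label{refl}
If $\widehat W_+$ is supported in $\{\xi_1\le0\}$ and $\widehat W_-$ in $\{\xi_1\ge0\}$, then $W=0$.
\end{lem}

\begin{proof}
The hypothesis gives $W=\mathcal GF(W)$, where
$$
\mathcal Gf(t)=i\int_{-\infty}^t\one_{p<0}\vT(t-s)f(s)ds-i\int_t^\infty\one_{p>0}\vT(t-s)f(s)ds .
$$
Let $W_h=W(\cdot,\cdot+he_1)$. We claim that $\|W_h-W\|_\R\lesssim|h|$. If not, there is a sequence $h\to0$ along which $z_h=(W_h-W)/\|W_h-W\|_\R$ tends to $0$ in distributions. We have $z_h=\mathcal Gf_h$, with $|f_h|\lesssim(|W|^{q-2}+|W_h|^{q-2})|z_h|$. By Lemma~\ref{mult}, $(z_h)$ is a bounded sequence, so $z_h\to0$ in $L^2_{\rm loc}$ by Lemma~\ref{tube}. Approximating $|W|^{q-2}$ in $L^{q/(q-2)}$ by bounded functions of compact support, we get $f_h\to0$ in $L^{q'}$. This contradicts $\|z_h\|_\R=1$.

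Thus $\partial_1W\in L^q$ and $\partial_1F(W)\in L^{q'}$. Hence $\partial_1W=\mathcal G\partial_1F(W)$ lies in $C(\R;L^2)$ and scatters to $\partial_1W_\pm$. The momentum is conserved:
$$
\frac d{dt}\la pW,W\ra=-2\,{\rm Re}\la F(W),\partial_1W\ra=0 .
$$
So $0\ge\la pW_+,W_+\ra=\la pW_-,W_-\ra\ge0$. By the support conditions $W_\pm=0$, and so $W=0$.
\end{proof}

\section{Unique continuation from a half-space}\label{uc}

In this section and in the proof of Proposition~\ref{key}, all objects depend on the index of a sequence, which we omit. Limits are taken along this sequence. Constants do not depend on the index, and $a\ll b$ means $a/b\to0$. We are given parameters with
\begin{equation}\label{par}
1\ll S\ll\Lambda\le S^2 .
\end{equation}
A quantity is \emph{negligible} if it is $O(e^{-c\Lambda})$ for some $c>0$. It remains so when raised to a positive power or multiplied by $e^{CS}$ or $\Lambda^C$. We set $H=\Lambda^3$ and $E_h=\bigcup_{|k|\le h}J_k$.

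\begin{prop}\label{half}
There is $\eta_1=\eta_1(N)>0$ with the following property. Let $w\in C(E_{2H};L^2)$ be bounded in $L^\infty L^2$, and assume that
\begin{enumerate}
\item[(a)] $\|w\|_I\lesssim1$ for all intervals $I\subset J_k$ with $|I|\le|J_k|/S$ and $|k|\le2H$;
\item[(b)] $\|\vL w+F(w)\|_{L^{q'}(E_{2H})}$ is negligible, and so is $\|\vT(\cdot-s)w(s)\|_{E_H}$ for both endpoints $s$ of $E_{2H}$;
\item[(c)] $\|w\|_I\le e^{CS}|I|^c+o(1)$, uniformly for intervals $I\subset E_1$;
\item[(d)] $\|w\|_{J_k\times\{x_1>0\}}\le\eta_1$ for $|k|\le H$.
\end{enumerate}
Then $\|w\|_{J_0\times\{x_1>-1/\Lambda\}}\to0$.
\end{prop}

\begin{proof}
Choose $\alpha$ and $R$ with $S\ll\alpha^2\ll R^2\ll\Lambda$. Then $R\le\alpha^2$, $H\le\alpha^C$, and $\|F(w)\|_{L^{q'}(E_{2H})}\le\alpha^C$ by (a). We call a quantity \emph{tiny} if it is $O(e^{-cR^2})$ for some $c>0$. It remains tiny when multiplied by $e^{C\alpha R}$.

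\medskip\noindent\textbf{Step 1.} \emph{The norm of $w$ on $E_{H/2}\times\{x_1>R\}$ is tiny.}

Let $\Phi(\xi)=\pi^{-1/2}\int_{-\infty}^\xi e^{-r^2}dr$, so that $\Phi(\xi)+\Phi(-\xi)=1$. For $t\in[0,1]$ put
$$
Gf(t)=i\int_0^t\Phi(-p)\vT(t-s)f(s)ds-i\int_t^1\Phi(p)\vT(t-s)f(s)ds .
$$
Then $\vL Gf=-f$. By (b) and Duhamel's formula from both ends of $E_{2H}$,
\begin{equation}\label{rep}
\|w-G(\one_{E_{2H}}F(w))\|_{E_H}\quad\text{is negligible.}
\end{equation}
For $\theta\ge0$ and $0<\pm\tau\le1$, a shift of contour gives
$$
e^{\theta x_1}\Phi(\mp p)\vT(\tau)e^{-\theta x_1}=\Phi(\mp(p+i\theta))\,e^{i\theta^2\tau+2\theta\tau p}\,\vT(\tau).
$$
We have $|\Phi(\xi\pm i\theta)|\le e^{\theta^2}\Phi(\xi)$, and likewise for $\Phi'$. So the multiplier on the right has $BV$ norm at most $Ce^{\theta^2}\int e^{2\theta|\tau|\xi}\Phi'(\xi)d\xi\lesssim e^{2\theta^2}$. Taking $\theta=d/4$ in Lemma~\ref{mult}, we obtain for $d\ge0$
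\begin{equation}\label{gauss}
\|\one_{x_1>r+d}\,Gf\|_{L^q\cap L^\infty L^2}\lesssim e^{-d^2/8}\|f\|_{L^{q'}}\quad\text{if }f\text{ is supported in }\{x_1\le r\}.
\end{equation}

Let $0=r_0<r_1<\cdots$, and let $\sigma_i$ be the maximum of $\|w\|_{J_k\times\{x_1>r_i\}}$ over $|k|\le H-i\Lambda^2$. Split the source in \eqref{rep} into its part in $\{x_1\le r_i\}$, its part in $E_{H-i\Lambda^2}\times\{x_1>r_i\}$, and the rest. By \eqref{gauss} and Lemma~\ref{mult},
$$
\sigma_{i+1}\le\alpha^Ce^{-(r_{i+1}-r_i)^2/8}+C(N)\sigma_i^{q-1}+O(e^{-c\Lambda}).
$$
Put $b_i=\eta_1^{(q/2)^i}$ and $r_{i+1}-r_i=C'(\log(\alpha/b_{i+1}))^{1/2}$ with $C'$ large. Since $q/2<q-1$, induction gives $\sigma_i\le b_i$ as long as $b_i\ge e^{-R^2}$, provided $\eta_1$ is small. Stop at the first $i$ with $b_i\le e^{-c_0R^2}$. Then $i\lesssim\log R$ and $r_i\lesssim i\sqrt{\log\alpha}+\sqrt{c_0}R$. For small $c_0$ we have $r_i\le R$ and $i\Lambda^2\le H/2$, and the claim follows.

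\medskip\noindent\textbf{Step 2.} \emph{Exponential decay.}

Let $f=F(w)\one_{E_{H/2}\times\{x_1<R\}}$ and $z(t)=\int_0^1\vT(t-s)f(s)ds$. By Step 1, \eqref{rep} and Lemma~\ref{mult}, $\|w-Gf\|_{E_{H/4}}$ is tiny. So is $\|z\|_{E_{H/4}}$, because up to a tiny error $iz$ is the difference of the two free solutions in (b).

For $\alpha\le\theta\le q\alpha$ we use the Green operator $G_\theta$ of Faddeev type that underlies the Carleman estimates of \cite{KPV,IK}:
$$
e^{\theta x_1}G_\theta f(t)=\int m^\theta_{t-s}(p)\vT(t-s)e^{\theta x_1}f(s)ds,\qquad
m_\tau^\theta(\xi)=i\,{\rm sgn}(\tau)\,e^{i\theta^2\tau+2\theta\tau\xi}\one_{\tau\xi<0}.
$$
Note that $\|m_\tau^\theta\|_{BV}\le3$. The spatial Fourier transform of $y=e^{\theta x_1}Gf$ solves
$$
\partial_t\widehat y=(-i|\xi|^2+2\theta\xi_1+i\theta^2)\widehat y+i\,\widehat{e^{\theta x_1}f}.
$$
Integrating from $t=0$ where $\xi_1<0$, and from $t=1$ where $\xi_1>0$, gives
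\begin{equation}\label{bdry}
e^{\theta x_1}(Gf-G_\theta f)(t)=-i\,m_t^\theta(p)\vT(t)y(0)+i\,m_{t-1}^\theta(p)\vT(t-1)y(1).
\end{equation}

Let $\zeta(x_1)$ be a smooth cut-off equal to $1$ for $x_1\le2R$ and to $0$ for $x_1\ge2R+1$. By \eqref{gauss}, $(1-\zeta)y(0)$ is tiny in $L^2$. The function $\zeta e^{\theta x_1}$ is a superposition of characters $e^{i\kappa x_1}$ with total weight at most $e^{C\alpha R}$. By Galilean invariance, multiplying the data by a character does not change the $L^q_x$ norms of a free solution. Since $Gf(0)=-i\Phi(p)z(0)$, we get
$$
\|\vT(\cdot)\zeta y(0)\|_{E_{H/4}}\lesssim e^{C\alpha R}\|z\|_{E_{H/4}},
$$
which is tiny. The last term in \eqref{bdry} is treated in the same way. Hence
\begin{equation}\label{rep2}
\|e^{\theta x_1}(w-G_\theta f)\|_{E_{H/4}\times\{x_1<R\}}\quad\text{is tiny, uniformly in }\theta\in[\alpha,q\alpha].
\end{equation}

Let $Z$ be the maximum of $2^{-|k|/(2q)}\|e^{q\alpha x_1}w\|_{J_k\times\{x_1<R\}}$ over $|k|\le H/2$. The terms with $|k|>H/4$ are at most $2^{-H/(8q)}e^{q\alpha R}\alpha^C\le1$. By (d),
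$$
\|e^{q\alpha x_1}f\|_{L^{q'}(J_k)}\le\alpha^C+\eta_1^{q-2}2^{|k|/(2q)}Z .
$$
So \eqref{rep2} and Lemma~\ref{mult} give $Z\le\alpha^C+C(N)\eta_1^{q-2}Z$. For small $\eta_1$ we conclude that
\begin{equation}\label{expo}
\|e^{q\alpha x_1}w\|_{E_1\times\{x_1<R\}}\le\alpha^C,\qquad\|(1+e^{q\alpha x_1})f\|_{L^{q'}(J_k)}\le\alpha^C2^{|k|/(2q)} .
\end{equation}

\medskip\noindent\textbf{Step 3.} \emph{An extremal cell.}

Suppose that the conclusion fails, and pass to a subsequence on which the norm in question is $\gtrsim1$. For integers $j,l$, let $a_{j,l}$ be the $L^q$ norm of $w\one_{E_1\times\{x_1<R\}}$ on the cell
$$
\{j\le\alpha^2t<j+1,\ \ l\le\alpha x_1<l+1\}.
$$
By (a), $a_{j,l}\lesssim1$. The set $J_0\times\{-1/\alpha<x_1<R\}$ meets $O(\alpha^5)$ cells. By Step 1, one of them has $a_{j_*,l}\ge\alpha^{-3}$, with $l\ge-1$.

Let $\nu$ be a large constant, and let $(j_0,l_0)$ maximize $a_{j,l}\,e^l\la j-j_*\ra^{-\nu}$. With $a=a_{j_0,l_0}$ we have
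\begin{equation}\label{max}
\alpha^{-3}e^{-l_0}\la j_0-j_*\ra^\nu\lesssim a,\qquad a_{j,l}\lesssim a\,e^{l_0-l}\la j-j_0\ra^\nu .
\end{equation}
In this step the exponents in $\alpha^C$ do not depend on $\nu$. By \eqref{expo}, $ae^{l_0}\le\alpha^C$. So $|j_0-j_*|\le\alpha$ if $\nu$ is large, and the cell $(j_0,l_0)$ is at time distance $\gtrsim1$ from the complement of $E_1$. We claim that $a\gtrsim1$.

Fix $1<\beta_0<\beta_1<\beta_2<q-1$ and $\psi\in C_c^\infty(\beta_1,\beta_2)$ with integral $1$. Put
$$
\overline G=\int G_{\alpha\beta}\,\psi(\beta)d\beta,\qquad\omega(d)=\max(e^{\beta_1d},e^{\beta_2d}).
$$
At time difference $\tau$, the operator-valued kernel of $G_{\alpha\beta}$ is $i\,{\rm sgn}(\tau)e^{i\alpha^2\tau\beta^2}$ times
$$
e^{-\beta(\alpha x_1-l_0)}\big(e^{2\alpha\beta\tau p}\one_{\tau p<0}\big)\vT(\tau)\,e^{\beta(\alpha x_1-l_0)} .
$$
Consider this operator from $L^{q'}$ of the slab $l$ to $L^q$ of the slab $l_0$. Each $\beta$-derivative of the middle multiplier has bounded $BV$ norm. So on ${\rm supp}\,\psi$, each $\beta$-derivative of the operator has norm $O(|\tau|^{-2/q}\omega(l-l_0))$. Integration by parts in $\beta$ shows that, for every $K$, the kernel of $\overline G$ between these slabs has norm
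$$
O\big(|\tau|^{-2/q}\la\alpha^2\tau\ra^{-K}\omega(l-l_0)\big).
$$

Now average \eqref{rep2} over $\beta$ on the cell $(j_0,l_0)$. For the part of $f$ outside $E_1$ use \eqref{expo} and $\omega(l-l_0)\le\omega(l)\omega(-l_0)$. This gives
$$
a\lesssim\sum_{j,l}\la j-j_0\ra^{-K}\omega(l-l_0)\,a_{j,l}^{q-1}+\alpha^{C-2K}\omega(-l_0),
$$
with $C$ independent of $K$. By \eqref{max}, $e^{-l_0}\lesssim\alpha^3a\lesssim\alpha^3$, so $\omega(-l_0)\lesssim\alpha^Ca$. The last term is therefore $o(a)$ for large $K$. In the sum we apply \eqref{max} directly when $l\ge l_0$. When $l<l_0$ we first use $a_{j,l}^{q-1}\lesssim a_{j,l}^{\beta_0}$. Both series converge for large $K$, because $\beta_2<q-1$ and $\beta_0<\beta_1$. Thus $a\lesssim a^{\beta_0}$, which proves the claim.

\medskip\noindent\textbf{Step 4.} \emph{Conclusion.}

Translate and dilate $w$ so that the extremal cell becomes $\Omega=[0,1)\times\{0\le x_1<1\}$, and call the result $\tilde w$. By (a) it is a bounded sequence on $[-T_*,T_*]$, where $T_*=\alpha^2/S\to\infty$. By \eqref{max} and Step 1,
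\begin{equation}\label{dec}
\|\tilde w\|_{[-\tau,\tau]\times\{x_1>d\}}\lesssim\tau^{\nu+1}e^{-d}+e^{-cR^2}\qquad(1\le\tau\le T_*,\ d\ge0).
\end{equation}
Since $\|\tilde w\|_\Omega\gtrsim1$, Lemma~\ref{tube} gives a symmetry $g$ with parameters $(t_0,x_0,\xi_0,\lambda)$. A fixed fraction of its tube lies in $\Omega$, so $\lambda$, $t_0$, $\lambda^2\xi_{0,1}$ and $x_{0,1}$ are bounded. By (c), $\lambda\ge e^{-CS}$.

Along a subsequence, $\lambda\xi_{0,1}\to\kappa\in[-\infty,\infty]$ and $g^{-1}\tilde w\to W\ne0$ in $L^2_{\rm loc}(\R^{1+N})$. By (b), $W$ solves the equation in \eqref{nls} on $\R$, and $\|W\|_\R<\infty$. We show that $\widehat W_+$ vanishes on $\{\xi_1+\kappa>0\}$.

Let $\widehat\phi$ be smooth and compactly supported in that set. Put $\rho=\min(T_*^{1/2},S)$ and $s_*=\rho/\lambda^2$, so that $1\ll\rho\lesssim s_*\le e^{CS}$. By Duhamel's formula, the variation of $\la g^{-1}\tilde w(s),\vT(s)\phi\ra$ over $s\ge s_0$ is $O(\|\vT(\cdot)\phi\|_{[s_0,\infty)})$. Hence this pairing tends to $\la W_+,\phi\ra$, uniformly for $s\in[s_*,2s_*]$.

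Choose $\xi_*$ with $\xi_*+\kappa>0$ and $\xi_*<\xi_1$ on ${\rm supp}\,\widehat\phi$. Then $\vT(s)\phi$ tends to $0$ in $L^2(\{y_1<2s\xi_*\})$ as $s\to\infty$. If $y_1\ge2s\xi_*$ and $s\in[s_*,2s_*]$, the corresponding point $(t,x)$ satisfies $|t|\lesssim\rho$ and
$$
x_1\ge x_{0,1}+2\lambda s(\xi_*+\lambda\xi_{0,1})\ge c\sqrt{\rho s_*}-C\ge\sqrt{s_*}.
$$
Average the pairing over $[s_*,2s_*]$, and use \eqref{dec} together with $\|\vT(s)\phi\|_{L^{q'}}\lesssim s^C$. We get
$$
|\la W_+,\phi\ra|\lesssim o(1)+s_*^C\big(e^{-\sqrt{s_*}}+e^{-cR^2}\big)\to0 .
$$

The same argument for negative times shows that $\widehat W_-$ vanishes on $\{\xi_1+\kappa<0\}$. If $\kappa$ is infinite, one scattering state vanishes, so $W=0$. If $\kappa$ is finite, a Galilean boost and Lemma~\ref{refl} give $W=0$. Both cases are contradictory.
\end{proof}

\section{Mass concentration}\label{mass}

Theorem~\ref{main} follows from a statement about finitely many scales.

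\begin{prop}\label{key}
Given $M,B,\eta>0$, there is $C_*=C_*(N,M,B,\eta)$ with the following property. Let $S\ge C_*$ and $n\ge e^{C_*S}$ be integers. Let $u$ be a solution of mass at most $M$ on the union of $n$ consecutive intervals $I_k$, and assume that on each of them
\begin{equation}\label{hyp}
\|u\|_I\le B\quad\text{for all intervals }I\subset I_k\text{ with }|I|\le|I_k|/S .
\end{equation}
Then $\|u\|_{I_k}<\eta$ for $S$ consecutive values of $k$.
\end{prop}

\begin{proof}
Suppose not. Then there is a sequence of counterexamples with $1\ll S\ll\log n$. Put
$$
\Lambda=\min\Big(S^2,\frac{\log n}{q+2}\Big),\qquad\delta=e^{-\Lambda},\qquad D=\delta^{-1}.
$$
Then \eqref{par} holds. By \eqref{hyp}, $\|u\|_{I_k}^q\lesssim S$. So $\|F(u)\|_{L^{q'}(I_k)}$ and each admissible Strichartz norm of $u$ on $I_k$ are $O(S)$.

Consider the free evolutions of the values of $u$ at the two ends of its interval. Their $L^q$ norms exceed $\delta$ on at most $O(\delta^{-q})$ of the $I_k$. Since $n\ge\delta^{-q-2}$, after a dilation both norms are at most $\delta$ on every $I_k$ with $|k|\le D+1$. From now on $|k|\le D$. Duhamel's formula from the appropriate end and Lemma~\ref{mult} give
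\begin{equation}\label{rad}
\|\vT(\cdot-s)u(s)\|_{I_k}\lesssim\delta+S\,2^{-|k-k'|/q}\qquad(s\in I_{k'}).
\end{equation}

\medskip\noindent\textbf{Step 1.} \emph{For every measurable set $E\subset I_k$,}
\begin{equation}\label{equi}
\|u\|_E\le e^{CS}\big(\delta+(|E|/|I_k|)^{1/(2q)}\big).
\end{equation}

By scaling we take $k=0$. On $[-2,-\frac12]$ the function $\varphi(t)=\|u(t)\|_{L^q}$ satisfies
$$
\varphi\le\varphi_0+\varphi_1+\mathcal K\varphi,\qquad\mathcal K\psi(t)=C\int_{-2}^t(t-s)^{-2/q}\varphi(s)^{q-2}\psi(s)ds .
$$
Here $\varphi_0$ comes from the free evolution, and $\|\varphi_0\|_{L^q}\lesssim\delta$. The term $\varphi_1\in L^q$ comes from the times before $-2$, and H\"older's inequality gives $\varphi_1(t)\lesssim S(t+2)^{-1/q}$.

The operator $\mathcal K\one_I$ has norm $O(\|u\|_I^{q-2})$ on $L^q$. The same holds for the norm $\|(t+2)^{1/q}\psi\|_{L^{2q}}$. Indeed, the Stein--Weiss inequality \cite{SW} applies from $L^b$ to $L^{2q}$ with this weight on both sides, because $\frac1{b'}=\frac3{2q}>\frac1q$. Divide $[-2,-\frac12]$ into $O(S)$ intervals on which both operator norms are at most $\frac12$, and solve successively. This shows that $(1-\mathcal K)^{-1}$ is positive and has norm at most $e^{CS}$ on both spaces. So on $I_0$, $\varphi$ is at most the sum of a function of norm $e^{CS}\delta$ in $L^q$ and one of norm $e^{CS}$ in $L^{2q}$. This proves \eqref{equi}.

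\medskip\noindent\textbf{Step 2.} \emph{The potential $V=|u|^{4/N}$ varies slowly.}

Let $X=\vT(t)x_1\vT(-t)=x_1-2tp$. Fix an even $\chi\in C_c^\infty(-2,2)$ that equals $1$ on $[-1,1]$ and is nonincreasing on $[0,\infty)$. A \emph{cut-off} is a product of at most two operators of the form $\chi(\frac{p-a}K)$, $\chi(\frac{X-a}K)$, or the identity minus one of these. Cut-offs commute with $\vL$. Up to unimodular factors, $e^{ihp/K}$ and $e^{ihX/K}$ are translations in $x_1$ by $h/K$ and $-2th/K$. By Fourier inversion, cut-offs are therefore uniformly bounded on every $L^r_x$.

Let $z_1,z_2$ be cut-offs of $u$. Let $\tau_h$ be a translation in $x_1$ by an amount $h(t)$ with $|h(t)|\le h_02^{-k/2}$. We claim that
\begin{equation}\label{slow}
\|(\tau_h-1)(z_1\bar z_2)\|_{L^{q/2}(I_k)}\le e^{CS}(\delta+h_0^c).
\end{equation}

We may take $k=0$ and $h_0\le1$. Fix $r\in(\frac{N+3}{N+1},\frac{N+2}N)$ with $\gamma=\frac{N+2}r-N<1$. Tao's theorem \cite{T1} (see \cite[Section 2]{BV}) says that
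$$
\|\vT(\cdot)\phi_1\,\vT(\cdot)\phi_2\|_{L^r(\R^{1+N})}\lesssim K^{-\gamma}\|\phi_1\|_{L^2}\|\phi_2\|_{L^2}
$$
when $\widehat\phi_1,\widehat\phi_2$ are supported in cubes whose sides and mutual distance are comparable to $K$. Summing over pairs of cubes, we get the same bound for the part of $\vT(\cdot)\phi_1\overline{\vT(\cdot)\phi_2}$ at spatial frequency $\sim K$, for arbitrary $\phi_1,\phi_2$. Also $\sum_K\min(1,Kh_0)K^{-\gamma}\lesssim h_0^\gamma$, the sum being over dyadic $K$. By \eqref{piece}, the function $d=(\tau_h-1)(z_1\bar z_2)$ therefore splits, for any $j\ge1$, as
$$
d=d_1+d_2,\qquad\|d_1\|_{L^{q/2}}\lesssim S^Cj^{-c},\qquad\|d_2\|_{L^r}\lesssim jh_0^\gamma .
$$

Next let $Y\ge1$, and take an admissible pair with space exponent $b>q$. Let $\kappa=\frac{b-q}{2b}$. The set of times at which $\|z_i(t)\|_{L^b}>Y^\kappa$ has measure $O(S^CY^{-c})$, and we apply \eqref{equi} to it. At all other times $\int_{|z_i|>Y}|z_i|^qdx\le Y^{-(b-q)/2}$. Hence $\|z_i\one_{|z_i|>Y}\|_{I_0}\le e^{CS}(\delta+Y^{-c})$. It follows that
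$$
|d|\le|d_1|+d_3+\min(|d_2|,2Y^2),\qquad\|d_3\|_{L^{q/2}}\le e^{CS}(\delta+Y^{-c}).
$$
The last term has $L^{q/2}$ norm $O(Y^2(jh_0^\gamma)^{2r/q})$. Taking $j$ and $Y$ to be small powers of $1/h_0$ proves \eqref{slow}.

We record two consequences, both uniform in $k$, $a$ and $K$.
\begin{enumerate}
\item[(A)] If $z$ is $u$ or a cut-off of $u$, then $[\chi(\frac{p-a}K),V]z$ is negligible in $L^{q'}(I_k)$ for $K\ge D2^{k/2}$. So is $[\chi(\frac{X-a}K),V]z$ for $K\ge D2^{-k/2}$.
\item[(B)] The product $z_1z_2$ is negligible in $L^{q/2}(I_k)$ if the spectral supports of $z_1$ and $z_2$ for $p$ are $D2^{k/2}$ apart, or if those for $X$ are $D2^{-k/2}$ apart.
\end{enumerate}
For (A), note that \eqref{slow} with $z_1=z_2=u$ gives $\|(\tau_h-1)V\|_{L^{q/(q-2)}(I_k)}\le e^{CS}(\delta+h_0^c)^{\min(1,2/N)}$, and write the cut-off as an average of translations. For (B), note that $X=e^{ix_1^2/4t}(-2tp)e^{-ix_1^2/4t}$. So in both cases $z_1\bar z_2$ has Fourier support in $|\xi_1|\gtrsim D2^{k/2}$. It is thus an average of its differences $(1-\tau_h)(z_1\bar z_2)$ against a Schwartz kernel of width $\sim\delta2^{-k/2}$, and \eqref{slow} applies.

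\medskip\noindent\textbf{Step 3.} \emph{Choice of a scale and of a center.}

Let $L=\lfloor\delta^{-c_1}\rfloor$, with $c_1\in(0,1)$ so small that the errors in (A) remain negligible after multiplication by $L$. Let $\mu$ be the spectral measure of $p$ for $u$ at the left end of $I_{-L}$. Let $\mu'$ be that of $X$ for $u$ at the right end of $I_L$. For a cut-off $\Pi$ we have $\frac d{dt}\la\Pi u,u\ra=i\la[\Pi,V]u,u\ra$. So (A) shows that for $t\in I_k$ and $|k|\le L$, up to negligible errors,
\begin{equation}\label{meas}
\begin{aligned}
\la\chi(\tfrac{p-a}K)u(t),u(t)\ra&=\textstyle\int\chi(\tfrac{\cdot-a}K)\,d\mu&&\text{if }K\ge D2^{k/2},\\
\la\chi(\tfrac{X-a}K)u(t),u(t)\ra&=\textstyle\int\chi(\tfrac{\cdot-a}K)\,d\mu'&&\text{if }K\ge D2^{-k/2}.
\end{aligned}
\end{equation}

Let $H_1=\Lambda^4$ and $\Gamma=2^{H_1}$. The sum over $k$ of
$$
(\mu\otimes\mu)\{\Gamma^{-2}\le2^{-k/2}|a-b|\le\Gamma^2\}+(\mu'\otimes\mu')\{\Gamma^{-2}\le2^{k/2}|a-b|\le\Gamma^2\}
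$$
is $O(H_1)$. So this quantity is negligible for some $|k|\le L/2$. Since $u$ is a counterexample, there is $k_1$ within $S$ of this $k$ with $\|u\|_{I_{k_1}}\ge\eta$. Dilate so that $k_1=0$. All the previous estimates then hold for $|k|\le H_1$, and
\begin{equation}\label{gap}
\{(a,b):\Gamma^{-1}\le|a-b|\le\Gamma\}\text{ has negligible measure for }\mu\otimes\mu\text{ and }\mu'\otimes\mu' .
\end{equation}

Apply Lemma~\ref{tube} on a subinterval of $I_0$ where $u$ has norm exactly $\eta$. We obtain a symmetry $g$ and a fixed $\psi\in C_c^\infty(\R^{1+N})$ such that $g\psi$ is supported in $I_0$ and $|\iint(g^{-1}u)\bar\psi|\gtrsim1$. Its scale satisfies $e^{-CS}\le\lambda\lesssim1$, by \eqref{equi}. Put $a_0=\xi_{0,1}$ and $a_0'=x_{0,1}-2t_0\xi_{0,1}$. Conjugation by $g$ turns $p-a_0$ into $p/\lambda$, and $X-a_0'$ into $\lambda y_1-2tp/\lambda$. Hence
$$
\|(p-a_0)g\psi(t)\|_{L^2}+\|(X-a_0')g\psi(t)\|_{L^2}\le e^{CS}\ll D .
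$$
Let $\Pi$ be a cut-off whose factors have symbol $1$ within distance $D$ of $a_0$ (for $p$) or of $a_0'$ (for $X$). Then $(1-\Pi^*)g\psi\to0$ in $L^\infty L^2$. So $|\iint(g^{-1}\Pi u)\bar\psi|\gtrsim1$, and therefore
\begin{equation}\label{low}
\|\Pi u\|_{L^\infty(I_0;L^2)}\gtrsim1,\qquad\|\Pi u\|_{I_0}\gtrsim1 .
\end{equation}

By \eqref{meas} and \eqref{low}, $\mu([a_0-2D,a_0+2D])\gtrsim1$. By \eqref{gap} and Fubini's theorem, this interval contains a point $a_*$ for which $\mu\{\Gamma^{-1}\le|a-a_*|\le\Gamma\}$ is negligible. We find $a_*'$ for $\mu'$ in the same way. After a boost and a translation, $a_*=a_*'=0$. Then \eqref{meas} and the monotonicity of $\chi$ show that, for $t\in I_k$ and $|k|\le H_1$, the following norms are negligible:
\begin{equation}\label{ann}
\begin{aligned}
&\|(\chi(p/K)-\chi(p/K'))u(t)\|_{L^2},&&D2^{k/2}\le K,K'\le\Gamma/2,\\
&\|(\chi(X/K)-\chi(X/K'))u(t)\|_{L^2},&&D2^{-k/2}\le K,K'\le\Gamma/2 .
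\end{aligned}
\end{equation}

\medskip\noindent\textbf{Step 4.} \emph{Isolation of one piece of the solution.}

Put
$$
\Pi_p=\chi(2p/\Gamma),\quad\Pi_p'=\chi(8p/\Gamma),\quad\Pi_X=\chi(2X/\Gamma),\quad\Pi_X'=\chi(8X/\Gamma),\qquad v=\Pi_X\Pi_pu .
$$
By \eqref{low}, $\|v\|_{I_0}\gtrsim1$. We claim that for $|k|\le H_1$,
\begin{equation}\label{iso}
\|\vL v+F(v)\|_{L^{q'}(I_k)}\quad\text{and}\quad\|v\|_{\{t\in I_k,\ |x_1|>D^2|t|^{1/2}\}}\quad\text{are negligible.}
\end{equation}

Since $[X,p]=i$, the commutator $[\chi(p/K),\chi(X/K')]$ has norm $O(1/(KK'))$ on $L^2$. By \eqref{ann}, $v$ therefore differs negligibly in $L^\infty(I_k;L^2)$ from each of
$$
\Pi_p'\Pi_Xu,\qquad\Pi_X'\Pi_pu,\qquad v_k=\chi\big(X/(D2^{-k/2})\big)\chi\big(p/(D2^{k/2})\big)u .
$$
Interpolation with another Strichartz norm shows that the differences are negligible in $L^q(I_k)$ too. From $x_1=X+2tp$ we get $\|x_1v_k(t)\|_{L^2}\lesssim D|t|^{1/2}$. The second claim in \eqref{iso} follows by the same interpolation.

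Next write $u-v=(1-\Pi_p)u+(1-\Pi_X)\Pi_pu$. Apply (B) to the first term with $\Pi_p'\Pi_Xu$, and to the second with $\Pi_X'\Pi_pu$. We find that $v(u-v)$ is negligible in $L^{q/2}(I_k)$. Since
$$
|Vv-F(v)|\lesssim|v||u-v|^{4/N}+|v|^{4/N}|u-v|,
$$
H\"older's inequality shows that $Vv-F(v)$ is negligible in $L^{q'}(I_k)$. Finally, $\vL v+Vv=-[\Pi_X\Pi_p,V]u$ is negligible by (A). This proves \eqref{iso}.

\medskip\noindent\textbf{Step 5.} \emph{Conclusion.}

After a reflection we have $\|v\|_{I_0\times\{x_1>0\}}\gtrsim1$. The function $|t|^{1/4}+|t|^{3/4}$ is concave on $t<0$. So its tangent line $\ell_s$ at any point $s$ satisfies $\ell_s(t)\gtrsim2^{|k|/4}|t|^{1/2}$ on $I_k$. For $a>0$ put
$$
\Psi(a)=\max\Big\{\|v\|_{\{t\in I_k,\ x_1>a\ell_s(t)\}}\ :\ |k|\le H_1,\ s\in\textstyle\bigcup_{|k'|\le H_1}I_{k'}\Big\}.
$$
This function is continuous and tends to $0$ as $a\to\infty$. If $\Psi(\delta)>\eta_1$, choose $a>\delta$ with $\Psi(a)=\eta_1$, and let $(k,s)$ attain the maximum. By \eqref{iso}, $\delta2^{|k|/4}\lesssim D^2$, so $|k|\lesssim\Lambda$. If $\Psi(\delta)\le\eta_1$, take $a=\delta$, $k=0$ and $s=-1$.

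Use a boost and a translation to move the hyperplane $x_1=a\ell_s(t)$ to $x_1=0$, and a dilation to move $I_k$ to $I_0$. Since $H\ll H_1$, in both cases the new function $v$ satisfies
$$
\|v\|_{I_k\times\{x_1>0\}}\le\eta_1\quad(|k|\le2H),\qquad\|v\|_{I_0\times\{x_1>-C\delta\}}\gtrsim1 .
$$
Define $w$ by the pseudo-conformal transformation
$$
v(t,x)=(1-t)^{-N/2}e^{-\frac{i|x|^2}{4(1-t)}}\,w\Big(\frac1{1-t},\frac x{1-t}\Big).
$$
It maps $I_k$ to $J_k$ with bounded distortion. It preserves free solutions, the half-space $\{x_1>0\}$, the mass, the $L^q$ norm, and the $L^{q'}$ norm of $\vL v+F(v)$. Recall that cut-offs are bounded on $L^q_x$ and commute with the free flow. So $w$ satisfies the hypotheses of Proposition~\ref{half}: (a) follows from \eqref{hyp}, (b) from \eqref{iso} and \eqref{rad}, (c) from \eqref{equi}, and (d) from the bounds above. But $\|w\|_{J_0\times\{x_1>-C\delta\}}\gtrsim1$, which contradicts that proposition.
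\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
It suffices to prove \eqref{precise}. Translate time so that $T=0$. Take $B$ from Corollary~\ref{stri}, a small $\eta=\eta(N)$, and $C_*$ from Proposition~\ref{key}. Put $C=B\sqrt{2C_*}$. Fix $k_0$ with $t_0=-2^{-k_0}\ge t_1$.

For $t$ near $0$, let $n$ be the largest integer such that $I_{2n}$ lies to the left of $t$, and let $S=\lfloor(\log n)/C_*\rfloor$. Then $\log|\log|t||\le2C_*S$. Suppose that \eqref{precise} fails for all $s\in[t_1,t]$. By Corollary~\ref{stri}, \eqref{hyp} holds for $k_0\le k\le2n$. Proposition~\ref{key} then gives $S$ consecutive indices in $(n,2n]$ with $\|u\|_{I_k}<\eta$. Let $s$ be the right end of the last of these intervals. By Duhamel's formula and Lemma~\ref{mult},
$$
\|\vT(\cdot-s)u(s)\|_{[s,0)}\le\|\vT(\cdot-t_0)u(t_0)\|_{[s,0)}+C(N,B)\,S\,2^{-S/q}+C(N)\eta^{q-1}.
$$
The first two terms tend to $0$ as $t\to0$. If $\eta$ is small and $t$ is close to $0$, the local theory gives $\|u\|_{[s,0)}<\infty$. This contradicts blow-up at time $0$.
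\end{proof}

\section{Further results}\label{further}

Concentration can fail at a given time if the mass responsible for blow-up is then a dispersed wave that will focus later. When $N\ge4$, the nonlinearity cannot create such a wave.

\begin{proof}[Proof of Theorem~\ref{high}]
\textbf{Part 1.} Suppose that no constant works. Then for each $n$ there is a blow-up solution of mass at most $M$ with $\vM(u(t),n\sqrt{T-t})<M_Q-\eps$ at times arbitrarily close to $T$. Choose such a time with $\|\vT(\cdot)u_0\|_{[t,T)}\le1/n$, and rescale $[t,T)$ to $[0,1)$. We obtain solutions $u_n$ with
$$
\|u_n\|_{[0,1)}=\infty,\qquad\vM(u_n(0),n)<M_Q-\eps,\qquad\|z_n\|_{[0,1)}\to0,
$$
where $z_n$ is a free solution that agrees with $u_n$ at some nonpositive time.

Apply Lemma~\ref{prof}. Its first alternative is impossible, because $\lambda_n\lesssim1$ and $W$ has mass at least $M_Q$. So the second holds, and $s_n=-t_n/\lambda_n^2\to-\infty$. Since $N\ge4$, the exponent $b=\frac{2N}{N+4}$ is at least $1$. For a Schwartz function $\phi$,
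$$
\|F(g_n^{-1}u_n)(s)\|_{L^b}\le M^{(q-1)/2},\qquad\|\vT(s)\phi\|_{L^{b'}}\lesssim|s|^{-2}.
$$
Duhamel's formula for $g_n^{-1}u_n$ therefore gives
$$
\big|\big\la g_n^{-1}[\vT(\cdot)u_n(0)-z_n](0),\phi\big\ra\big|\lesssim\int_{-\infty}^{s_n}|s|^{-2}ds\to0 .
$$
Also $g_n^{-1}z_n\to0$ in $L^q(\Theta\times\R^N)$. Hence the weak limit of $g_n^{-1}[\vT(\cdot)u_n(0)]$ is zero, which contradicts the second alternative.

\medskip\noindent\textbf{Part 2.} We may assume $\eps\le M_Q/2$. By part 1 and H\"older's inequality,
$$
\|u(s)\|_{L^q}^q\ge\frac{c(N,M,\eps)}{T-s}\qquad(t_*<s<T).
$$
Rescale $[t,T)$ to $[-1,0)$. Then $\|u\|_{I_k}\ge\eta$ for all $k\ge0$, with $\eta=\eta(N,M,\eps)>0$. Take $B$ from Corollary~\ref{stri} and $C_*$ from Proposition~\ref{key}. Put $S=\lceil\max(C_*,B^2/r^2)\rceil$ and $n=\lceil e^{C_*S}\rceil$.

By Proposition~\ref{key}, \eqref{hyp} fails for some $0\le k<n$. Corollary~\ref{stri} then gives $s\in I_k$ with $\vM(u(s),r|s|^{1/2})\ge M_Q-\eps$. Since $\log(1/|s|)\le n\le e^{C/r^2}$, the proof is complete.
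\end{proof}

\begin{rmk}
Part 2 used the dimension only through part 1. By \eqref{ker}, it therefore also holds for $N\le3$ when $\|u_0\|_{L^2}^2<2M_Q$, with a constant that may depend on $u$.
\end{rmk}

\end{document}
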